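\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\ve{\varepsilon}
\def\ls{\lesssim}
\def\la{\langle}
\def\ra{\rangle}
\def\vp{\varphi}
\DeclareMathOperator{\av}{av}

\title[Collective pinning of a vortex lattice]{Collective pinning of a planar vortex lattice by a weak random potential: the Larkin--Ovchinnikov law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the London model of a two-dimensional vortex lattice in a Gaussian pinning potential of small amplitude $\ve$. We prove that the critical current of the weakly strained lattice is of exact order $\ve^2$, as predicted by the collective pinning theory of Larkin and Ovchinnikov. The result holds at every vortex density, for samples whose size lies between $\ve^{-11/10}$ and $\exp(\ve^{-c})$; some upper restriction on the size is necessary. The displacements are vector valued and no comparison principle is available. The proof combines a renormalization of the scales below the Larkin length with a multiscale estimate, which shows that a fixed fraction of any long quasistatic motion of the lattice takes place by jumps.
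\end{abstract}

\maketitle

\section{Introduction}

A current in a type-II superconductor pushes the vortices sideways, and the resistance vanishes only as long as inhomogeneities hold them in place. The largest current for which they do so is the critical current. A hole can trap vortices by itself. Weak impurities cannot, and the forces that they exert on a rigid vortex lattice average to zero. Larkin and Ovchinnikov \cite{L,LO} argued that such impurities nevertheless pin the lattice collectively, through its elastic deformations. In two dimensions they predicted a critical current proportional to the square of the amplitude of the disorder. Their argument underlies the physical theory of weak pinning (see the review \cite{Bl} and the experiments \cite{KT}).

The purpose of this work is to prove this prediction for vortices with the London interaction.

Let us recall the related mathematical results. For the Ginzburg--Landau functional, pinning by an oscillating coefficient was treated in \cite{ASS}, by finitely many holes in \cite{AB}, and by a large number of small holes by Berlyand and Rybalko \cite{BR}, whose paper is our starting point. These works describe global minimizers, whereas a state that carries a transport current is only metastable. Applied currents were included in \cite{ST} for finitely many vortices, and in \cite{DS} at the mean-field level, where the rigidity of the lattice is not seen.

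Pinning by random media has been proved for scalar interfaces \cite{DDS,BT,DJS}, and sharp scaling of the threshold is known for curves among random obstacles \cite{CDO}. These proofs depend on monotonicity. For vector-valued surfaces in a random potential, the fluctuations of ground states are estimated in \cite{DEHP}. We know of no earlier proof of the Larkin--Ovchinnikov law for interacting vortices.

We now describe the model. Let $\Lambda=\mathbb Ze_1+\mathbb Ze_2$ be the triangular lattice with cells of unit area. The sample is the torus $\mathbb R^2/N\Lambda$. It contains $N^2$ vortices at the points $z+u(z)$, $z\in\Lambda/N\Lambda$, with energy
\begin{equation}\label{london}
\frac12\sum_{z}\sum_{z'\in\Lambda\setminus0}U\bigl(z'+u(z+z')-u(z)\bigr)
+\ve\sum_zV(z+u(z))-\sum_zF\cdot u(z).
\end{equation}
Here $U(Y)=K_0(|Y|/\lambda)$ is the London interaction. The penetration depth $\lambda>0$ is arbitrary, which in our units means that the vortex density is arbitrary. The Lorentz force $F$ is the applied current turned by a right angle. The pinning potential is $V=k*\zeta$, where $\zeta$ is white noise on the torus and $k\in C_0^\infty(\mathbb R^2)$ is radial. We assume that the impurities couple to the lattice:
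\begin{equation}\label{couple}
\hat k(q)\ne0\quad\text{for some } q\ne0\text{ with } q\cdot\Lambda\subset2\pi\mathbb Z .
\end{equation}
The \emph{strain} of $u$ is $\max_{z,i}|u(z+e_i)-u(z)|$. We call $u$ \emph{elastic} if its strain is at most $\ve^{3/5}$. This bound excludes dislocations, and it is far above the strain of order $\ve$ that the disorder is expected to produce. The critical force $F_c$ is the supremum of the numbers $t$ such that \eqref{london} has an elastic local minimizer whenever $|F|\le t$.

In short, our result is that with probability close to one
\begin{equation}\label{law}
c\,\ve^2\le F_c\le C\ve^2\qquad\text{for}\quad \ve^{-11/10}\le N\le\exp(\ve^{-c}).
\end{equation}
The full statement, which also allows nonuniform currents, is Theorem \ref{main} in Section \ref{s4}.

The heuristic reason for \eqref{law} is as follows. Moving a block of $R\times R$ vortices by one lattice spacing costs an elastic energy of order $1$, and changes the pinning energy by about $\ve R$. Blocks of the Larkin size $R=1/\ve$ should therefore adjust independently. Each of them should sustain a total force of order $1$, that is, $\ve^2$ per vortex.

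The proof has to overcome three difficulties. First, the scales below the Larkin length contribute a divergent energy of order $\log(1/\ve)$ per block. We remove it in Section \ref{s2}, by freezing the displacement in the noise as in the theory of singular stochastic equations \cite{GIP,OW}. Second, a strained lattice is out of register with a well that would trap the unstrained one. In Section \ref{s3} we control the strain by the combination of shift invariance and concentration used in \cite{DEHP}, iterated over scales as in \cite{AS}. We then find wells that are bistable in the sense of Labusch \cite{La}. Third, rare wells must be shown to hold the whole lattice. In Section \ref{s4} this is done by a multiscale argument, related to that of \cite{BT}, and by a penalty that charges only the jumps of a motion. The notion of stability used there comes from rate-independent systems \cite{MR}.

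\section{Correctors and a priori bounds below the Larkin length}\label{s2}

We pass to the labels $x=\ve z\in\ve\Lambda$ and do not rescale $u$. The symbol $\int$ denotes $\ve^2$ times the sum over lattice points (over one period for periodic functions). It defines $\la\cdot,\cdot\ra$, $\|\cdot\|_1$, the measure $|B|$ and the average $\av_B$. By $\nabla$ we mean the difference quotients along $e_1,e_2$, so the strain is $\ve\|\nabla u\|_\infty$. Set
$$
f=F/\ve^2,\qquad \xi(x,a)=\ve^{-1}V(x/\ve+a).
$$
We write $\xi(u)$ for $x\mapsto\xi(x,u(x))$, and primes denote derivatives in $a$. Constants in $\ls$ depend only on $\lambda,k,q$ unless stated otherwise. We fix
$$
\kappa=10^{-3},\qquad\gamma=10^{-4},\qquad\nu=\gamma/20 .
$$

The harmonic part of the interaction is $E(u)=\frac12\la Lu,u\ra$, where
$$
Lu(x)=\ve^{-2}\sum_{0<|z|\le\ve^{-1/100}}D^2U(z)\bigl(u(x)-u(x+\ve z)\bigr).
$$
The symbol of $L$ is even and comparable to $|p|^2$ in the Brillouin zone (see the Appendix). Hence $E(u)$ is comparable to $\int|\nabla u|^2$. Also, $|Lu|$ is bounded by a constant times the supremum of $|\nabla^2u|$ within distance $C\ve^{0.99}$.

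The linear terms of the interaction sum to zero. In the term $z'$ of \eqref{london}, multiply what remains after removing the constant, linear and harmonic parts by a smooth cutoff at $|u(z+z')-u(z)|\approx C|z'|\ve^{3/5}$. The resulting function has gradient $\ls\ve^{6/5}e^{-c|z'|}$. We obtain a smooth functional
\begin{equation}\label{H}
H(u)=E(u)+A(u)+\int\xi(u),\qquad |A(v)-A(u)|\ls\ve^{1/5}\int|\nabla(v-u)|,
\end{equation}
defined for all periodic $u$. For elastic $u$, the energy \eqref{london} equals $H(u)-\int f\cdot u$ up to a constant. The functional $E+A$ is unchanged by shifts of $x$ and by adding constants to $u$. We denote by $H'$ the gradient of $H$ with respect to $\la\cdot,\cdot\ra$.

A \emph{square} is a set $B_r(y)=y+[-r,r)e_1+[-r,r)e_2$, and a \emph{scale} is a number $2^i\ve$, $i\ge0$. Put
$$
|\vp|_{b,B}=\max_{j\le2}\,b^j\sup_B|\nabla^j\vp| .
$$
We omit $B$ when it is clear. A \emph{$b$-test function} is a function $\psi$ supported in some $B_b(x)$ with $|\psi|_b\le b^{-2}$. If $s\ge b$, a partition of unity writes an $s$-test function as a combination of $O(s^2/b^2)$ $b$-test functions with coefficients $O(b^2/s^2)$. So a bound for $b$-test functions also holds, up to a constant, for $s$-test functions.

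Let $S_\ve$ be the identity. For scales $b>\ve$ let $S_b$ be the Fourier multiplier with symbol $\sigma(bp)$, where $\sigma$ is smooth, even, equal to $1$ near $0$, and has small support. Put $\Delta_b=S_b-S_{2b}$ and $\tilde\Gamma_b=L^{-1}\Delta_b$. The kernel of $\tilde\Gamma_b$ is even, has mean zero, and satisfies $|\nabla^j\tilde\Gamma_b(x)|\le C_{j,n}b^{-j}(1+|x|/b)^{-n}$. For $b<1$ let $\Gamma_b$ be this kernel, cut off smoothly and evenly at distance $b^{0.95}$. Then $\Gamma_b-\tilde\Gamma_b$ and its derivatives are smaller than any power of $b$.

\begin{lemma}\label{blocks}
Let $\|w\|_1\le W$, let $s$ be a scale and $d\ge10s$. Suppose that, for some constant vector $c_0$, we have $|\la Lw-c_0,\psi\ra|\le\Phi$ for all $s$-test functions supported in $B_d(x)$. Then
$$
|\nabla^j\Delta_sw(x)|\le C_{j,n}\,s^{2-j}\bigl(\Phi+(s/d)^nWs^{-4}\bigr).
$$
\end{lemma}

\begin{proof}
One test function shows that $|c_0|\ls\Phi+Ws^{-4}$. Write $\Delta_sw=\tilde\Gamma_s(Lw-c_0)$ and split the kernel $\nabla^j\tilde\Gamma_s$ smoothly at distance comparable to $d$. The near part is a combination of $s$-test functions of total weight $\ls s^{2-j}$. In the far part, move $L$ to the kernel.
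\end{proof}

In all applications the last term is negligible for large $n$. We combine the lemma with Taylor's formula. Let $b\le s\le R$ and $M_t=\max_{j\le3}t^j\sup_{B_{4s}}|\nabla^j\Delta_tw|$. The quadratic Taylor polynomial $Q$ of $S_sw$ satisfies
\begin{equation}\label{taylor}
|S_bw-Q|_{b,B_{3s}}\ls\sum_{b\le t<R}\min\{1,(s/t)^3\}M_t+s^3WR^{-5}.
\end{equation}
Here and below, parameters are rounded to scales when needed. If $M_t\ls\Phi t^2$, the sum is $\ls\Phi s^2$.

We turn to the disorder. Fix a square $B_r(y)$, with $r$ large and $r\le\ve^{-3/5}$, and a \emph{reference} $P$. By this we mean a quadratic polynomial with values in $\mathbb R^2$ such that $\ve|\nabla P|\le\ve^{1/6}$ on $B_r(y)$. An event is \emph{local} if it depends only on $\zeta$ in $B_{5r/\ve}(y/\ve+P(y))$. A quadratic polynomial $Q$ is \emph{admissible} on $B_s(x)\subset B_r(y)$ if on that square
$$
\ve|\nabla Q|\le\ve^{1/6},\qquad|Q-P|\le\min\{r/\ve,(r/s)^{10}\}.
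$$
We write $\bar b=b^{9/10}$. The next lemma is proved in the Appendix.

\begin{lemma}\label{noise}
There is a local event $\mathcal N(r,y,P)$ of probability at least $1-\exp(-r^c)$ on which the following holds for all scales $b\le r^{-\gamma}$.

{\rm(N1)} If $Q$ is admissible on $B=B_b(x)$, $|\vp|_{b,B}\le\log(1/b)$ and $\psi$ is a $b$-test function on $B$, then $|\la\xi^{(n)}(Q+\vp),\psi\ra|\le b^{-1-\kappa}$ for $0\le n\le3$.

{\rm(N2)} Let $Q$ be admissible on $B_{3\bar b}(x)$, and let $Z$ be one of
$$
\xi'(Q)\cdot\Gamma_b\xi'(Q),\qquad\xi''(Q)\Gamma_b\xi'(Q),\qquad
L\Gamma_{b'}\xi'(Q)\cdot\Gamma_b\xi'(Q)\quad(b\le b'\le b^{0.99}).
$$
Then $|\la Z-c_Z,\psi\ra|\le b^{1/50}$ for all $\bar b$-test functions on $B_{\bar b}(x)$. The constant $c_Z$ is deterministic and independent of $x$ and $Q$. It is zero for the second product.

If $\ve^{-11/10}\le N\le\exp(\ve^{-c})$, there is also an event $\mathcal O$ of probability at least $1-\exp(-\ve^{-c})$ on which $|DV|\le K:=\ve^{-1/100}$ and

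{\rm(N3)} $|\int(\xi(v)-\xi(u))|\ls K\int_{B_{t+2\ve}}(1+|\nabla u|+|\nabla v|)$ whenever $u=v$ outside a square $B_t$.
\end{lemma}

In the rest of this section we work on $\mathcal N(r,y,P)$. Differentiating along a segment, we see that any two functions $v,v'$ of the form $Q+\vp$ in (N1), with the same $Q$, satisfy
\begin{equation}\label{lip}
|\la\xi^{(n)}(v)-\xi^{(n)}(v'),\psi\ra|\ls b^{-1-\kappa}|v-v'|_b,\qquad n\le2 .
\end{equation}
We call $v$ \emph{$b$-flat} in a region if for each of its points $x$ there is an admissible $Q$ with $|v-Q|_{b,B_{3\bar b}(x)}\le b^{3/4}$. We call $X$ a \emph{$b$-corrector} of $v$ if $v$ is $b$-flat and
$$
|X+\Gamma_b\xi'(v)|_b\ls b^{6/5}.
$$
Then $|X|_b\ls b^{1-\kappa}$ by (N1). Up to small errors, a corrector leaves the pinning force unchanged and shifts the energy density by a constant.

\begin{lemma}\label{onescale}
Let $\beta\le r^{-\gamma}$. For each scale $b<\beta$ let $v_b=v_{2b}+X_b$, where $X_b$ is a $b$-corrector of $v_{2b}$. There are deterministic constants $c_b,c_{b,b'}$ such that, for $\bar b$-test functions $\psi$ inside the region considered,
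\begin{gather}
|\la\xi'(v_b)-\xi'(v_{2b}),\psi\ra|\ls b^{1/50},\label{force}\\
|\la\xi(v_b)-\xi(v_{2b})-c_b,\psi\ra|+\sum_{b\le b'<\beta}|\la LX_{b'}\cdot X_b-c_{b,b'},\psi\ra|\ls b^{1/200}.\label{energy}
\end{gather}
\end{lemma}

\begin{proof}
Let $Q$ be the polynomial for $v_{2b}$. For $n=0,1$,
$$
\xi^{(n)}(v_b)-\xi^{(n)}(v_{2b})=\int_0^1\xi^{(n+1)}(v_{2b}+tX_b)X_b\,dt .
$$
By \eqref{lip}, replacing $v_{2b}+tX_b$ by $Q$ changes the pairing with $\psi$ by $O(b^{3/4-2\kappa})$. Also $|X_b+\Gamma_b\xi'(Q)|_b\ls b^{6/5}$, so by (N1) replacing $X_b$ by $-\Gamma_b\xi'(Q)$ changes it by $O(b^{1/5-\kappa})$. Now (N2) gives \eqref{force} and the bound on the first term of \eqref{energy}.

For $b'>b^{0.99}$ take $c_{b,b'}=0$. The pointwise bounds $b'^{-1-\kappa}b^{1-\kappa}$ sum to $O(b^{0.008})$. For $b'\le b^{0.99}$ we have $|v_{2b'}-Q|_b\ls b^{3/4}$, and hence $LX_{b'}=-L\Gamma_{b'}\xi'(Q)+O(b^{-4/5})$. So $LX_{b'}\cdot X_b$ is within $O(b^{1/5-\kappa})$ of the third product in (N2). There are $O(\log(1/b))$ such terms.
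\end{proof}

We call $u$ a \emph{$\beta$-equilibrium} if its strain is at most $\ve^{1/5}$ and $|H'(u)-f|\le\beta^{-1/2}$ for some constant vector $f$. We say that $u$ is \emph{close to $P$} on $B_r(y)$ if $\av_{B_r(y)}|u-P|\le r^{5/2}$. In that case we set
$$
w=1_{B_r(y)}(u-P),\qquad u_b=P+S_bw,
$$
so that $W=\|w\|_1\ls r^{9/2}$.

\begin{proposition}\label{apriori}
Let $\beta\le r^{-\gamma}$ be a scale, and let $u$ be a $\beta$-equilibrium close to $P$. Then the following holds in $B_{r-r^{0.96}}(y)$ for all scales $b\le\beta$.

{\rm(a)} $|\la\xi'(u),\psi\ra|+|\la Lu-f,\psi\ra|\ls b^{-1-\kappa}$ for $b$-test functions $\psi$.

{\rm(b)} $\Delta_bw$ is a $b$-corrector of $u_{2b}$. Both $u_b$ and $u_{2b}$ are $b$-flat, with error $O(b^{4/5-\kappa})$.

{\rm(c)} $|\la\xi'(u)-\xi'(u_\beta),\psi\ra|\ls1/s$ for $s$-test functions with $\beta\le s\le1$.

{\rm(d)} If $\beta\approx r^{-\gamma}$, then on each square of size $s=r^{1/10}$ the function $u$ is within $O(r^{2\gamma}s^2)$ of a quadratic polynomial.
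\end{proposition}

\begin{proof}
By \eqref{H}, for $b$-test functions with $b\le\beta$,
\begin{equation}\label{eq}
|\la Lu+\xi'(u)-f,\psi\ra|\ls b^{-4/5}.
\end{equation}
The strain bounds give $|u-P|\le r/(2\ve)$ on $B_r(y)$. We prove by induction on $b$ that
\begin{equation}\label{ind}
|\la\xi'(u),\psi\ra|\le2b^{-1-\kappa},\qquad|\la\xi'(u)-\xi'(u_b),\psi\ra|\le b^{-1/2}.
\end{equation}
At step $b$ we shrink the square by a constant times $d_b=r^{0.95}b^{1/100}$. The total loss is $O(r^{0.95})$.

Suppose that the first bound in \eqref{ind} holds up to the scale $b$. Then \eqref{eq} gives (a). Lemma \ref{blocks}, with $c_0=f-LP$, gives $M_t\ls b^{-1-\kappa}t^2$ for $b\le t\le R_b:=d_bb^{1/100}$. By \eqref{taylor} with $s=\bar b$, both $u_b$ and $u_{2b}$ are within $O(b^{4/5-\kappa})$ of a quadratic polynomial $Q$ on $B_{3\bar b}$. Summing the finer blocks gives $|u-u_b|\ls b^{1-\kappa}$. Hence $|\nabla Q|\ls\ve^{-4/5}+b^{-0.15}$ and $|Q-P|\ls Wb^{-2}$, so $Q$ is admissible. If the second bound in \eqref{ind} holds too, then \eqref{eq} and \eqref{lip} give
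$$
\Delta_bw=\tilde\Gamma_bLw=-\Gamma_b\xi'(u_{2b})+O(b^{6/5})
$$
in the norm $|\cdot|_b$. This is (b).

For $b=\ve$ the second bound is trivial, and the first is (N1) with $Q=P+\text{const}$. Let $b>\ve$, and let $b_1$ be the smallest scale with $\bar b_1\ge b$. Thus $b^{10/9}\le b_1<b$. Summing \eqref{force} over the scales below $b_1$ gives $|\la\xi'(u)-\xi'(u_{b_1}),\psi\ra|\ls1$. Let $Q$ be the polynomial given by the flatness of $u_{b_1}$. Then \eqref{lip} at the scale $b_1$ yields
$$
|\la\xi'(u)-\xi'(Q),\psi\ra|\ls1+b_1^{-1/4-\kappa}\ls b^{-0.3}.
$$
With (N1) at the scale $b$, this proves the first bound. So $u_b$ is $b$-flat. Since $|u_b-u_{b_1}|\ls b^{1-\kappa}$, its polynomial is within $O(b^{3/4})$ of $Q$ on $B_{3b}$. Now \eqref{lip} gives the second bound.

For $s\ge\beta^{9/10}$, the sum of \eqref{force} over $b<\beta$ gives (c). For smaller $s$ use \eqref{ind}. Finally, (d) is \eqref{taylor} with $\Phi=\beta^{-1-\kappa}\ls r^{2\gamma}$ and $R=r^{0.94}$.
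\end{proof}

We next construct competitors whose small scales are adjusted to the disorder. Let $\chi$ be a smooth cutoff that equals $1$ on $B_{r/2+1}(y)$ and is supported in $B_{r/2+2}(y)$. Put
$$
G=\sum_{b<\beta}\Gamma_b,\qquad J(v)=\int\chi\,\bigl(\xi(v)-Lv\cdot G\xi'(v)\bigr).
$$
If (N1) applies to $v$ at all scales $b<\beta$, then $|G\xi'(v)|\ls\beta^{1-\kappa}$.

\begin{lemma}\label{expansion}
Let $u$ be as in Proposition \ref{apriori}, with $f=0$ and $r\le\ve N/10$. Let $\vp$ be supported in $B_{r/2}(y)$, with $|\nabla^j\vp|\le\beta^{19/20-j}$ for $j=1,2$. Then there is $v$, equal to $u$ outside $B_{r/2+1}(y)$, such that $|v-u-\vp|\ls\beta^{1-\kappa}$ and
\begin{equation}\label{exp}
H(v)-H(u)=\la Lu_\beta,\vp\ra+E(\vp)+J(u_\beta+\vp)-J(u_\beta)+O(r^2\beta^{1/200}).
\end{equation}
\end{lemma}

\begin{proof}
Set $\vp_\beta=\vp$ and, for $b<\beta$,
$$
\vp_b=\vp_{2b}+\Gamma_b\bigl[\xi'(u_{2b})-\xi'(u_{2b}+\vp_{2b})\bigr].
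$$
Let $v_b=u_b+\vp_b$ and $v=u+\vp_\ve$. The supports grow by $O(\beta^{0.95})$ in total. We claim that $|\vp_b-\vp_{2b}|_b\ls b^{1-\kappa}$. If this holds at the larger scales, then on each $B_{3\bar b}$ the function $\vp_{2b}$ is within $O(\bar b(\beta^{-1/20}+b^{-\kappa}))=O(b^{0.85})$ of a constant in $|\cdot|_b$. So $v_{2b}$ is $b$-flat, and (N1) gives the claim. By (b), $X_b=v_b-v_{2b}$ is a $b$-corrector of $v_{2b}$.

Write $[\,\cdot\,]$ for an expression minus its value for $\vp=0$. All these differences are supported where $\chi=1$. By the symmetry of $L$,
\begin{align*}
E(v)-E(u)&=\la Lu_\beta,\vp\ra+E(\vp)
+\Bigl[\sum_{b<\beta}\int\chi\Bigl(Lv_\beta+\tfrac12LX_b+\sum_{b<b'<\beta}LX_{b'}\Bigr)\cdot X_b\Bigr],\\
\int(\xi(v)-\xi(u))&=\Bigl[\int\chi\,\xi(v_\beta)+\sum_{b<\beta}\int\chi\,(\xi(v_b)-\xi(v_{2b}))\Bigr].
\end{align*}
Apply \eqref{energy}; the constants cancel in the brackets. For the remaining term, $|Lv_\beta|\ls\beta^{-21/20}$ by (a). Since $|v_{2b}-v_\beta|_b\ls\beta^{1-\kappa}$, we get from \eqref{lip}
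$$
\sum_{b<\beta}X_b=-G\xi'(v_\beta)+O(\beta^{6/5}).
$$
Finally, $|A(v)-A(u)|\ls\ve^{1/5}r^2(\beta^{-1/20}+\ve^{-\kappa})\ls r^2\beta^{0.15}$.
\end{proof}

\section{Energy barriers via shift invariance of the disorder}\label{s3}

Let $\theta>0$ be small. We call $u$ \emph{stable} if its strain is at most $\ve^{1/4}$ and
\begin{equation}\label{stable}
H(u)\le H(v)+2\theta\|v-u\|_1\quad\text{for all }v .
\end{equation}
Then $|H'(u)|\le2\theta$. More generally, $u$ is an \emph{almost minimizer} if its strain is at most $\ve^{1/5}$, $|H'(u)|\le1$, and $H(u)\le H(v)+3\theta\|v-u\|_1+2$ for all $v$. Our aim is to show that the lattice cannot move far through stable states without a jump.

In this section $\rho_0\le r\le\rho_1$, where $\rho_0$ is a large constant and $\rho_1$ is arbitrary. We take $\theta$, and then $\ve$, small depending on $\rho_1$, and $o(1)$ refers to $\ve\to0$. \emph{No other constant depends on $\rho_1$.}

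We shall often pass from a square $B_r(y)$ with reference $P$ to smaller squares. The \emph{net} of $P$ consists of the polynomials $P+Q$, where the coefficients of $Q$ at $y$ lie in $r^{-3}\mathbb Z\cap[-r^5,r^5]$. On a given subsquare we keep those that are references there. The net has at most $r^C$ elements. Every polynomial obtained below from \eqref{taylor} is within $1$ of the net.

\subsection{Decay of the force and control of the strain}

\begin{proposition}\label{decay}
There is a local event of probability at least $1-\exp(-r^c)$ on which every almost minimizer close to $P$ satisfies $|\la Lu,\psi\ra|\le r^{-1-2\nu}$ for all $(r/4)$-test functions on $B_{r/4}(y)$.
\end{proposition}

\begin{proof}
We work on $\mathcal N(r,y,P)$. Take scales $m\approx r^\gamma$ and $\beta\approx r^{-100\gamma}$, and put $h=u_m$. Let $\mathcal C$ be the class of functions $v$ supported in $B_{r/2}$ with
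$$
|v|\le r^{4\gamma},\qquad|\nabla^jv|\le r^{4\gamma}\beta^{1-j}\quad(j=1,2,3).
$$
Since $u$ is an $r^{-\gamma}$-equilibrium, Proposition \ref{apriori}(a) and Lemma \ref{blocks} show that on $B_{3r/4}$ the function $u_\beta-h$ obeys these bounds with $Cr^{3.2\gamma}$ in place of $r^{4\gamma}$. They also give $|Lh|\ls r^{2\gamma}$. So $v^*=\chi_1(u_\beta-h)\in\mathcal C$, where $\chi_1$ is a cutoff between $B_{r/2-1}$ and $B_{r/2}$.

Let $\vp_0=tr^2\psi$ with $t=\pm rm^{-1/6}$. For $v\in\mathcal C$ we apply Lemma \ref{expansion} with $\vp=\vp_0+v-v^*$. Introduce
$$
I(h_0,h_1;v)=E(v)+\la Lh_0,v\ra+\int\chi\,\bigl(\xi(h_1+v)-Lv\cdot G\xi'(h_1+v)\bigr).
$$
In \eqref{exp} we may replace $u_\beta$ by $h+v^*$. Indeed, only a layer of area $O(r)$ is affected, and by (N1) the error is $O(r\beta^{-2})$. Dropping $Lh$ and $L\vp_0$ from $J$ costs $O(r^{2+2\gamma}\beta^{1-\kappa})$. Moreover $E(\vp_0)\ls t^2$ and $|\la L\vp_0,v\ra|\ls|t|r^{4\gamma}$. The left side of \eqref{exp} is at least $-3$ for small $\theta$. Therefore
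\begin{equation}\label{compare}
\la Lh,\vp_0\ra+I(h,h+\vp_0;v)-I(h,h;v^*)\ge-Cr^2m^{-1/3}\quad\text{for all }v\in\mathcal C .
\end{equation}

The class $\mathcal C$ has an $r^{-1/2}$-net $\mathcal C_0$ in the $C^2$ norm, whose cardinality is bounded independently of $\ve$. The family of all possible $h$ and $h+\vp_0$ has a deterministic $r^{-1/2}$-net $\mathcal H$ in $C^2(B_r)$ with
$$
\log\#\mathcal H\ls r^2m^{-1}\log r .
$$
To see this, note that $|\nabla^jS_mw|\le C_jr^{9/2}m^{-j}$ for all $j$. So Taylor polynomials of a fixed degree approximate $S_mw$ on squares of size $m^{1/2}$. Since $|\nabla^2\vp_0|\ls1/r$, affine functions do the same for $\vp_0$. By \eqref{lip}, passing to the nets changes $I$ by $O(r^{3/2}\beta^{-2})$.

For $h_0,h_1\in\mathcal H$ let $M(h_0,h_1)=\min_{v\in\mathcal C_0}I(h_0,h_1;v)$. The variables $I$ are Gaussian, and their means do not depend on $h_1$. Their variances are $\ls r^2$, because $|G(\chi Lv)|\ls1$. By Gaussian concentration and a union bound, outside an event of probability $e^{-r}$,
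$$
|M(h_0,h_1)-\mathbb EM(h_0,h_1)|\le r^2m^{-1/3}\quad\text{for all }h_0,h_1\in\mathcal H .
$$
The function $h_1$ enters the covariance of $I(h_0,h_1;v)$ and $I(h_0,h_1;v')$ only through the values of $k*k$ and its derivatives at the points
$$
(x-x')/\ve+h_1(x)-h_1(x')+v(x)-v'(x').
$$
Only pairs with $|x-x'|\le C(r)\ve$ contribute, and for them $h_1(x)-h_1(x')=o(1)$. So the covariance matrix, which has bounded size, is independent of $h_1$ up to $o(1)$. Hence so is $\mathbb EM(h_0,h_1)$.

Choosing the best $v$ in \eqref{compare}, we obtain $\la Lh,\vp_0\ra\ge-Cr^2m^{-1/3}$ for both signs of $t$. Thus $|\la Lh,\psi\ra|\ls r^{-1}m^{-1/6}$. It remains to note that $|\la L(u-h),\psi\ra|\ls r^{4\gamma-2}$.
\end{proof}

\begin{lemma}\label{regular}
Let $r'=r^{1/10}$. There is a local event $\mathcal R(r,y,P)\subset\mathcal N(r,y,P)$ of probability at least $1-\exp(-r^c)$ on which the following holds. Let $u$ be an almost minimizer close to $P$, and let $B'=B_{2r'}(y')$ with $y'\in B_{r/2}(y)$.

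{\rm(i)} On $B'$ the function $u$ is within $O(r'^{1-2\nu})$ of a quadratic polynomial.

{\rm(ii)} If $\av_{B_r}|u-P-a|\le r^{1-\nu}$ for an affine $a$, then $|u-P-a'|\ls r'^{1-2\nu}$ on $B'$ for an affine $a'$ with $|\nabla a'-\nabla a|\ls r^{-\nu/5}$.
\end{lemma}

\begin{proof}
Let $R=r^{1-\nu/10}$ and $r^{1/100}\le t\le R$. Apply \eqref{taylor} with $r^{1-\nu/200}$ as the largest scale. On each square $B_{8t}\subset B_{3r/4}$ it shows that $u$ is within
$$
O(r^{2\gamma}t^2+t^3r^{-1/2+\nu/40})\ll t^{5/2}
$$
of an element of the net. Let $\mathcal R$ be the intersection of $\mathcal N$ with the events of Proposition \ref{decay} for all such scales $t$, all such squares centered on a grid of mesh $t$, and all elements of the net.

On $\mathcal R$, Lemma \ref{blocks} gives $M_t\ls t^{1-2\nu}$ for these $t$. The finer blocks contribute $O(r^{2\gamma+1/50})$. Now (i) follows from \eqref{taylor}.

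For (ii), the same bounds on $M_t$ hold for $\tilde w=1_{B_r}(u-P-a)$, and $\|\tilde w\|_1\ls r^{3-\nu}$. Let $a'-a$ be the affine Taylor polynomial of $S_{r'}\tilde w$ at $y'$. Its slope is
$$
\ls\sum_{t\ge r'}t^{-2\nu}+r^{3-\nu}R^{-3}\ls r^{-\nu/5}.
$$
The error on $B'$ is $\ls\sum_{t<R}\min\{1,(r'/t)^2\}M_t+r'^2r^{3-\nu}R^{-4}\ls r'^{1-2\nu}$.
\end{proof}

\subsection{Bistable wells}

We need two observations. First, for $e\in\Lambda$ the field $u(\cdot-\ve e)-e$ describes the same vortices as $u$ with new labels. This relabeling preserves $H$, stability and almost minimality. For bounded $e$ and small strain it replaces $u$ by $u-e+o(1)$.

Second, let $|H'(u)|\le1$ and $|DV|\ls K$. The identity $\Delta_bu=\tilde\Gamma_bLu$ and \eqref{H} give $|\nabla\Delta_bu|\ls bK/\ve$. Hence, without any assumption on the strain,
\begin{equation}\label{crude}
|\nabla(u-S_su)|\ls sK/\ve .
\end{equation}

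Let $q_1=q$, and let $q_2$ be its rotation by $\pi/3$.

\begin{lemma}\label{pin}
There are constants $\delta,p_0>0$ and a local event $\mathcal P(r,y,P)$ of probability at least $p_0$ such that the following holds on $\mathcal P\cap\mathcal O$. Let $u$ be stable, and let $|u-P-a|\le r^{1-\nu}/2$ on $B_r(y)$ for an affine $a$ with $|\nabla a|\le1/2$ and $|a(y)|\le\rho_1$. Then there are integers $n_1,n_2$ such that
\begin{equation}\label{well}
|q_i\cdot(u-P)-(2n_i+1)\pi|\le2\pi/3\quad\text{on }B_\delta(y),\qquad i=1,2 .
\end{equation}
\end{lemma}

\begin{proof}
We choose a small constant $\mu$, and then a much smaller $\delta$.

\emph{Step 1: planting a well.} Let $\omega\ge0$ be smooth, supported in $B_1(0)$, with integral $1$. Let $\omega_\delta=\delta^{-2}\omega((\cdot-y)/\delta)$. Let $x(Y)$ be the inverse of $x\mapsto x/\ve+P(x)$ near $y$. Using \eqref{couple}, set
$$
\zeta_1(Y)=\frac{\ve\mu}{\hat k(q)}\,\omega_\delta(x(Y))\sum_{i=1,2}\cos\bigl(q_i\cdot x(Y)/\ve\bigr),\qquad\|\zeta_1\|_{L^2}\ls\mu/\delta .
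$$
Consider the radii $r,r^{1/10},r^{1/100},\dots$, down to $\rho\in[\rho_0,\rho_0^{10})$. Let $\mathcal E$ be the intersection of the events $\mathcal R(\cdot,y,P)$ for these radii. Then $\mathbb P(\mathcal E)\ge1/2$ for large $\rho_0$. Define $\mathcal P=\{\zeta-\zeta_1\in\mathcal E\}$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
$$
\mathbb P(\mathcal P)\ge\mathbb P(\mathcal E)^2\exp(-\|\zeta_1\|^2_{L^2})\ge p_0 .
$$

In the rest of the proof $\xi$ and $H^0$ refer to the noise $\zeta-\zeta_1$. Thus $H=H^0+\Pi$, with $\Pi(v)=\ve^{-1}\int(k*\zeta_1)(x/\ve+v(x))$. The envelope of $\zeta_1$ varies slowly, and its phases have gradients $q_i+o(1)$. Since $q_i\cdot x/\ve\in2\pi\mathbb Z$, for bounded $v-u$ we get
\begin{equation}\label{Pi}
\Pi(v)=\mu\sum_i\int\omega_\delta\cos\bigl(q_i\cdot(v-P)\bigr)+o(1).
\end{equation}
The integrand of $\Pi$ and its gradient in $v$ are $O(\mu\delta^{-2})$. At a point $x\notin B_{2\delta}(y)$ they vanish unless $|v-u|\ge c\delta/\ve$. So $g=-\Pi'(u)$ is supported in $B_{2\delta}$, with $|g|\ls\mu\delta^{-2}$. Also $|\Pi(v)|\le C\mu+\theta\|v-u\|_1$ for all $v$. Consequently
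$$
H^0(u)\le H^0(v)+3\theta\|v-u\|_1+1 .
$$

\emph{Step 2: descent to the radius $\rho$.} Following Ekeland \cite{Ek}, let $u'$ minimize $H^0(v)+\|v-u\|_1$. The last inequality gives $\|u'-u\|_1\le2$. It also gives the energy inequality of an almost minimizer of $H^0$ for $u'$. Clearly $|(H^0)'(u')|\le1$. By \eqref{crude} with $s=\ve^{1/4}$,
$$
|\nabla(u'-u)|\ls sK/\ve+s^{-3}\ls\ve^{-0.76}.
$$
So $u'$ is an almost minimizer of $H^0$.

Apply Lemma \ref{regular}(ii) to $u'$ at the successive radii. Before each application, relabel $u$ and $u'$ so that the current affine function has $|a(y)|\le2$. The changes of slope are summable, so the slopes stay below $1$, and $u'$ is close to $P$ at each radius. At the end $\av_{B_\rho}|u-P|\ls\rho$, so $u$ itself is close to $P$ on $B_\rho(y)$.

Take $\beta\approx\delta^{25}$. Then $u$ is a $\beta$-equilibrium of $H^0$. From now on we use Proposition \ref{apriori} and Lemma \ref{expansion} in $B_\rho(y)$, whose size is bounded.

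\emph{Step 3: the scales between $\beta$ and $\delta^{1/10}$.} We claim that $|\la\xi'(u),\psi\ra|\le s^{-1-2\kappa}$ for $s$-test functions in $B_{\rho/2}$ with $s\le\delta^{1/10}$. This is known for $s\le\beta$. We continue by induction, shrinking the square by $O(d_s)$ as before.

If the claim holds below $s$, then the proof of Lemma \ref{blocks} gives
\begin{equation}\label{pinblocks}
\Delta_bw=\tilde\Gamma_bg+O(b^{1-2\kappa})\quad\text{in }|\cdot|_b,\qquad\beta\le b\le s .
\end{equation}
It also gives $M_t\ls b^{-1-2\kappa}t^2+1$ for $b\le t\le R_b$. By \eqref{taylor}, $u_b$ and $u_{2b}$ are within $O(1)$ of an admissible polynomial on each square of size $b$. So (N1) and \eqref{lip} apply to them. Since $\|g\|_1\ls1$, the norms $|\tilde\Gamma_bg|_{b,B}$ have a bounded sum over a partition into such squares $B$. Telescoping from $u_s$ to $u_\beta$, we find
\begin{equation}\label{tele}
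|\la\xi'(u_\beta),\psi\ra|\ls s^{-1-\kappa}+\sum_{\beta\le b<s}b^{-1-\kappa}\Bigl(b^{1-2\kappa}+\frac{b^2}{s^2}\Bigr)\ls s^{-1-\kappa}.
\end{equation}
Here we used $\beta^{-3\kappa}\le\delta^{-1/10}\le1/s$. Proposition \ref{apriori}(c) now closes the induction.

We have $|\tilde\Gamma_bg|\ls\mu b^2/\delta^2$, $|\nabla\tilde\Gamma_bg|\ls\mu/b$ and $|\nabla S_{\delta^{1/10}}w|\ls\delta^{-3/10}$. Sum the blocks, using \eqref{pinblocks} for the values when $b\le\delta$ and for the gradients when $b>\delta$. This gives
\begin{equation}\label{osc}
\operatorname{osc}_{B_\delta}(u-P)\ls\mu+\delta^{1/2}.
\end{equation}

\emph{Step 4: instability at the top of the cosine.} Choose $e$ with $q_1\cdot e=\pi$ and $q_2\cdot e=0$, and $n$ with $2^n\delta\approx\delta^{1/2}$. Let $\chi_j$ be a cutoff between $B_{2^j\delta}(y)$ and $B_{2^{j+1}\delta}(y)$. Put $\vp=n^{-1}\sum_{j=1}^n\chi_je$. Then
$$
\vp=e\ \text{ on }B_{2\delta},\qquad E(\vp)\ls1/n,\qquad\|L\vp\|_1\ls1,
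$$
and Lemma \ref{expansion} applies to $\pm\vp$.

For $|t|\le1$, the estimate \eqref{tele} also holds for $u_\beta+t\vp$. Indeed, $\Delta_b\vp=\tilde\Gamma_bL\vp$ has the properties of $\tilde\Gamma_bg$ that were used, and $\vp-S_\beta\vp=O(\beta^2\delta^{-2})$ in $|\cdot|_\beta$. Therefore
$$
\Bigl|\int\bigl(\xi(u_\beta\pm\vp)-\xi(u_\beta)\bigr)\Bigr|\ls\sum_{j\le n}(2^j\delta)^{1-\kappa}\ls\delta^{0.4}.
$$
The other term of $J$ changes on a set of area $O(\delta)$, where its density is $O(\beta^{-2\kappa})=O(\delta^{-0.05})$.

Insert the two competitors in \eqref{stable} and take the average. The terms $\pm\la Lu_\beta,\vp\ra$ cancel. By \eqref{exp} and \eqref{Pi},
$$
2\mu\int\omega_\delta\cos\bigl(q_1\cdot(u-P)\bigr)\ls\frac1n+\delta^{0.4}+\beta^{1/200}+\theta+o(1).
$$
Fix $\mu$ small and then $\delta$ small. In view of \eqref{osc}, the function $q_1\cdot(u-P)$ then has oscillation less than $1/2$ and cosine at most $1/3$ on $B_\delta$. Undoing the relabeling changes it by an element of $2\pi\mathbb Z$ plus $o(1)$. This proves \eqref{well} for $i=1$. The case $i=2$ is the same.
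\end{proof}

\subsection{Jumps are unavoidable}

Put $\eta=1/|q|$. For a finite sequence $\mathbf u=(u^0,\dots,u^n)$ and a set $B$, define the \emph{jump length}
$$
\mathcal J_B(\mathbf u)=\sum_{i=1}^n\int_B\bigl(|u^i-u^{i-1}|-\eta\bigr)_+ .
$$
It is additive in $B$, and steps of size at most $\eta$ do not contribute to it.

\begin{proposition}\label{barrier}
There is a constant $c_*>0$ such that for large $r$ there is a local event $\mathcal B(r,y,P)\subset\mathcal N(r,y,P)$, of probability at least $1-\exp(-r^c)$, with the following property. On $\mathcal B\cap\mathcal O$, if all $u^i$ are stable and close to $P$, and $\mathcal J_{B_r(y)}(\mathbf u)<c_*$, then $|u^i-u^0|\le r$ on $B_{r/2}(y)$ for all $i$.
\end{proposition}

\begin{proof}
Let $r'=r^{1/10}$ and $r''=r^{1/100}$. The event $\mathcal B$ requires $\mathcal R(r,y,P)$. In addition, for each $y'\in B_{r/2}(y)$ on a grid of mesh $r'$ and each $P'$ in the net, it requires two things:
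\begin{itemize}
\item the event $\mathcal R(r',y',P')$ occurs;
\item each of the $100\times100$ equal parts of $B_{r'/2}(y')$ contains a \emph{well}, that is, a point $y''$ for which $\mathcal P(r'',y'',P')$ occurs.
\end{itemize}
By locality, each part offers at least $c(r'/r'')^2$ independent trials with success probability $p_0$. This gives the probability bound.

Fix $y'$ and let $B'=B_{2r'}(y')$. By Lemma \ref{regular}(i), each $u^i$ is within $O(r'^{1-2\nu})$ of a quadratic polynomial on $B'$. Choose $P'$ in the net with this property for $u^0$. We prove by induction that $|u^i-u^0|\le Cr'^{1-2\nu}$ on $B'$.

Suppose that this holds for the indices below $i$. As $\mathcal J_{B'}<c_*$, we have $\av_{B'}|u^i-u^{i-1}|\ls1$. All norms on quadratic polynomials are equivalent, so $|u^i-u^{i-1}|\ls r'^{1-2\nu}$ on $B'$. Thus $u^0,\dots,u^i$ are all within $r'^{1-\nu}$ of $P'$. By Lemma \ref{regular}(ii) with $a=0$, they satisfy the hypothesis of Lemma \ref{pin} at every well.

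If one of the integers in \eqref{well} changed in some step, this step would have size at least $2\eta$ throughout $B_\delta(y'')$. That is excluded if $c_*=\eta\delta^2$. So $|u^i-u^0|\ls1$ at every well. A quadratic polynomial on $B'$ is bounded by a constant times its maximum over the wells, by Markov's inequality. Hence $|u^i-u^0|\le Cr'^{1-2\nu}$ on $B'$, with $C$ independent of the induction hypothesis.
\end{proof}

\section{Critical force via multiscale analysis. The Larkin--Ovchinnikov law}\label{s4}

We use radii $r_0<r_1<\dots<r_{l+1}=\ve^{-3/5}$ with $r_j=r_{j-1}^{10}$. The index $l$ is chosen so that $r_0\in[\rho_*,\rho_*^{10})$, where $\rho_*$ is a large constant. We take $\rho_1=\rho_*^{10}$ in Section \ref{s3} and fix $\theta$ accordingly. After Proposition \ref{msa}, constants may depend on these choices.

An \emph{equilibrium} is an elastic $u$ for which $H'(u)$ is constant. Equilibria and stable states are $\beta$-equilibria for every $\beta\le1$.

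\subsection{Hierarchy of good squares}

\begin{proposition}\label{msa}
There are constants $c_1,C_1>0$ with the following property. For $r=r_j$ with $j\le l$, and $B=B_r(y)$ with reference $P$, there is a local event $\mathcal G(r,y,P)$ of probability at least $1-\exp(-r^c)$ such that on $\mathcal G\cap\mathcal O$:

{\rm(U)} Every equilibrium close to $P$ satisfies $\int_{B^-}|\omega*\xi'(u)|\le C_1|B|$, where $B^-=B_{r-r^{0.97}}(y)$.

{\rm(L)} Let $u^0,\dots,u^{n-1}$ be stable, and let $u^n$ be arbitrary. Suppose that on $B$ each $u^i$, $i<n$, is within $r^{9/4}$ of a quadratic polynomial, which is $P$ for $i=0$. If $n$ is the first index with $\av_B|u^n-u^0|\ge r^{5/2}/2$, then
$$
\mathcal J_B(\mathbf u)\ge c_1\int_B|u^n-u^0| .
$$
\end{proposition}

Before the proof we record a consequence of (L). Suppose that each $u^i$, $i<n$, is stable and is within $r^{9/4}$ on $B$ of some reference for which (L) holds. Cut the sequence each time its average distance from the previous cut reaches $r^{5/2}/2$. Applying (L) to the complete pieces, we get, with no condition on $n$,
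\begin{equation}\label{chain}
\mathcal J_B(\mathbf u)\ge c_1\Bigl(\int_B|u^n-u^0|-r^{5/2}|B|\Bigr).
\end{equation}

\begin{proof}
We prove (U) and (L) by induction on $j$, with constants $C^{(j)}$ and $c^{(j)}\le1$. In (L), each $u^i$ with $i<n$ is close to $P$. Equivalence of norms on quadratic polynomials gives $|u^{n-1}-u^0|\ls r^{5/2}$ on $B$. So the last step alone shows that for every $Z\subset B$,
\begin{equation}\label{last}
\mathcal J_Z(\mathbf u)\ge\int_Z|u^n-u^0|-Cr^{5/2}|Z| .
\end{equation}

For $j=0$ take $\mathcal G=\mathcal B$. Proposition \ref{apriori}(a) gives (U). Suppose that $\mathcal J_B<c_*$. Then Proposition \ref{barrier} gives $|u^{n-1}-u^0|\le r$ on $B_{r/2}$, and hence $|u^{n-1}-u^0|\ls r^{9/4}$ on $B$. The last step then has average size at least $r^{5/2}/3$, which contradicts $\mathcal J_B<c_*$. So $\mathcal J_B\ge c_*$. Together with \eqref{last} this gives (L), with $c^{(0)}>0$ depending on $\rho_*$.

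Let $j\ge1$ and $r'=r_{j-1}$. Cover $B^-$ by disjoint squares $B'$ of size $r'$. Call such a square good if the event $\mathcal G$ occurs for it with every reference in the net of $P$. A square is bad with probability at most $r^C\exp(-r'^c)$. The elements of the net differ from $P$ by $O(r^7)\ll1/\ve$, and $r\ll\ve N$. So by locality, squares at mutual distances at least $Cr'$ are bad independently.

Let $\mathcal G(r,y,P)$ be the event that $\mathcal N(r,y,P)$ occurs and at most $r$ squares are bad. Among more than $r$ bad squares there are $cr$ independent ones. So the second condition fails with probability at most $(r^C\exp(-r'^c))^{cr}\le e^{-r}$.

By Proposition \ref{apriori}(d), on every $B'$ each equilibrium or stable state close to $P$ is within $r'^{9/4}$ of an element of the net. So the induction hypothesis applies on the good squares.

For (U), the sets $B'^-$ of the good squares cover $B^-$, except for a set of measure $\ls r'^{-0.03}|B|$. On that set $|\omega*\xi'(u)|\ls r^{2\gamma}$ by Proposition \ref{apriori}(a). Thus we can take
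$$
C^{(j)}=C^{(j-1)}+Cr^{2\gamma-0.003}.
$$
For (L), use \eqref{chain} on each good square, and \eqref{last} on the rest $Z$ of $B$. Since $|Z|\ls r^{-0.03}|B|$, we obtain
$$
\mathcal J_B\ge c^{(j-1)}\Bigl(\int_B|u^n-u^0|-Cr^{5/2-0.03}|B|\Bigr)\ge c^{(j-1)}(1-Cr^{-0.03})\int_B|u^n-u^0| .
$$
The losses are summable over $j$. So $C^{(j)}$ stays bounded and $c^{(j)}$ stays bounded away from zero.
\end{proof}

From now on $r=r_l=\ve^{-3/50}$ and $D=r^{5/2}=\ve^{-3/20}$. Let $\Omega_\ve$ be the intersection of $\mathcal O$ with the events $\mathcal N(r_{l+1},y,P)$ and $\mathcal G(r,y,P')$. Here $y$ runs over all labels, $P$ over the constants in $\Lambda/N\Lambda$, and $P'$ over the net of $P$. There are at most $N^4\ve^{-C}$ such events. After decreasing $c$, we get $\mathbb P(\Omega_\ve)\ge1-\exp(-\ve^{-c})$ for $N\le\exp(\ve^{-c})$.

A field of strain at most $\ve^{1/5}$ is close to a constant on $B_{r_{l+1}}(y)$, because $\ve^{-4/5}\ll r_{l+1}^{3/2}$. So on $\Omega_\ve$, Proposition \ref{apriori} applies around every point. By its part (d), on every square $B_r(y)$ the estimate (U) holds for all equilibria, and \eqref{chain} holds for all sequences with stable $u^0,\dots,u^{n-1}$.

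\subsection{Lower bound}

For $B=B_r(y)$ define
$$
\Psi_B(v)=\inf\Bigl\{\int_B|u^0|+\mathcal J_B(\mathbf u):\ n\ge0,\ u^n=v,\ u^0,\dots,u^{n-1}\text{ stable}\Bigr\}.
$$
Let $\Psi(v)=|B_r|^{-1}\int\Psi_{B_r(y)}(v)\,dy$. This penalty has three properties.
\begin{itemize}
\item[(P1)] $|\Psi_B(v)-\Psi_B(v')|\le\int_B|v-v'|$ and $\Psi_B(0)=0$. To see this, change the last element of the sequence.
\item[(P2)] If $v$ is stable and $\|v'-v\|_\infty\le\eta$, then $\Psi(v')\le\Psi(v)$. To see this, append $v'$ to the sequence.
\item[(P3)] On $\Omega_\ve$ we have $\Psi_B(v)\ge c_1(\int_B|v|-D|B|)$, by \eqref{chain}.
\end{itemize}

\begin{lemma}\label{lower}
On $\Omega_\ve$, let $f$ be any periodic field with $|f|\le c_1\theta/2$. Then $H(v)-\int f\cdot v+\theta\Psi(v)$ has a minimizer $u$. Its strain is at most $\ve^{4/5}$, and it minimizes $H(v)-\int f\cdot v$ among all $v$ with $\|v-u\|_\infty\le\eta$.
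\end{lemma}

\begin{proof}
The functional is continuous by (P1) and coercive by (P3), so a minimizer $u$ exists. By (P1) it satisfies \eqref{stable}. We have to bound its strain.

Let $M=\|u\|_\infty$ and $\ell=10r+\sqrt M$. Let $B_t$ be the squares on the torus centered at a point where $|u|=M$, and put
$$
\mathcal D(t)=\int_{B_t}(|\nabla u|^2+|u|).
$$
Compare $u$ with $v=(1-\chi)u$, where $\chi$ is now a cutoff between $B_{t+\ell}$ and $B_{t+2\ell}$. Note that $|u\nabla\chi|^2\ls|u|$, since $\ell^2\ge M$. We have
$$
E(v)-E(u)=-E(\chi u)-\la L(\chi u),v\ra\le-c\int_{B_t}|\nabla u|^2+C\bigl(\mathcal D(t+3\ell)-\mathcal D(t)\bigr).
$$
Next, use (P3) for the squares $B_r(y)\subset B_{t+\ell}$, on which $v=0$, and (P1) for the others. This gives
$$
\Psi(v)-\Psi(u)\le-c_1\int_{B_t}|u|+\int_{B_{t+3\ell}\setminus B_t}|u|+D|B_{t+\ell}| .
$$
The force term changes by at most $(c_1\theta/2)\int_{B_{t+2\ell}}|u|$. By (N3) and \eqref{H}, the remaining terms change by at most $CK\int_{B_{t+3\ell}}(1+|\nabla u|+|u|^{1/2})$. Since $K^2\le D$, minimality and Young's inequality give
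$$
\mathcal D(t)\le C\bigl(\mathcal D(t+3\ell)-\mathcal D(t)\bigr)+CD|B_{t+3\ell}| .
$$
Thus $\mathcal D(t)\le\vartheta\,\mathcal D(t+3\ell)+CD|B_{t+3\ell}|$ with a constant $\vartheta<1$. As $\mathcal D$ is bounded and $|B_{j\ell}|\ls j^2|B_\ell|$, iteration yields $\mathcal D(\ell)\ls D|B_\ell|$. The discrete Sobolev inequality in the plane now gives
$$
M\ls\av_{B_\ell}|u|+\Bigl(\log\frac\ell\ve\int_{B_\ell}|\nabla u|^2\Bigr)^{1/2}\ls D+\ell\Bigl(D\log\frac\ell\ve\Bigr)^{1/2}.
$$
Because $\ell^2\ls D+M$, it follows that $M\le\ve^{-0.16}$.

By \eqref{crude} with $s=\ve^{1/2}$ we get $|\nabla u|\ls\ve^{-1/2}(K+M)$. So the strain is at most $\ve^{1/4}$, and $u$ is stable. Then (P2) shows that $u$ minimizes $H(v)-\int f\cdot v$ for $\|v-u\|_\infty\le\eta$.

Finally, Proposition \ref{apriori}(a) now applies around every point, with $\beta\approx r_{l+1}^{-\gamma}$. Summing the blocks below the scale $1$, we obtain $|\nabla u|\ls\ve^{-\kappa}+r_{l+1}^{2\gamma}+M$. So the strain is at most $\ve^{4/5}$.
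\end{proof}

\subsection{Upper bound}

Let $u$ be an equilibrium with $H'(u)=f$. The interaction forces sum to zero, so $f$ is the mean of $\xi'(u)$ over the torus. Up to a factor $1+o(1)$, it is therefore the mean of $\omega*\xi'(u)$. Averaging (U) over all centers $y$, we get on $\Omega_\ve$
\begin{equation}\label{upper}
|f|\le2C_1 .
\end{equation}

\subsection{Collective pinning theorem}

Recall that $F=\ve^2f$, and that on elastic states \eqref{london} coincides with $H-\int f\cdot u$ up to a constant. Lemma \ref{lower} and \eqref{upper} therefore give our main result.

\begin{theorem}[Larkin--Ovchinnikov law]\label{main}
Let $\lambda>0$, and let $k$ satisfy \eqref{couple}. There are $c,C,\ve_0>0$ such that for $0<\ve<\ve_0$ and $\ve^{-11/10}\le N\le\exp(\ve^{-c})$ the following holds with probability at least $1-\exp(-\ve^{-c})$.

{\rm(i)} For every force $F=F(z)$, constant or not, with $\max_z|F(z)|\le c\ve^2$, the energy \eqref{london} has a local minimizer $u$ of strain at most $\ve^{4/5}$. It minimizes \eqref{london} among all elastic $v$ with $\|v-u\|_\infty\le1/|q|$.

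{\rm(ii)} For every constant force with $|F|\ge C\ve^2$, the energy \eqref{london} has no elastic critical point.

In particular, $c\ve^2\le F_c\le C\ve^2$.
\end{theorem}

The upper restriction on $N$ cannot simply be dropped. The mechanism is the one found by Coppersmith \cite{Co} for charge density waves: a rare region without pinning overloads its boundary.

\begin{proposition}
Fix a small $\ve$ and $t>0$. With probability tending to one as $N\to\infty$, there is no elastic critical point for any constant $F$ with $|F|\ge t$.
\end{proposition}

\begin{proof}
Fix $R$. The event that $|DV|\le t/2$ on a given square of size $10R$ has positive probability, and distant squares are independent. So with probability tending to one such a square exists. For elastic $u$ it contains a block of $R\times R$ vortices with consecutive labels. Sum their equilibrium equations. The forces inside the block cancel, and the forces from outside total $O(R)$. Hence $|F|\le\ve t/2+C/R<t$ for large $R$.
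\end{proof}

\begin{remark}
The proof uses only that $U$ is even, smooth away from the origin and exponentially decaying with its derivatives, and that \eqref{phonon} below holds. Part (ii) makes no claim about strongly strained lattices or lattices with dislocations, which are observed to be pinned more strongly \cite{ORB}. We have not treated vortex lines in three dimensions or the full Ginzburg--Landau functional.
\end{remark}

\section{Appendix}

\subsection*{Stability of the triangular lattice}

We used that, for $p$ in the Brillouin zone and $|v|=1$,
\begin{equation}\label{phonon}
\sum_{z\in\Lambda\setminus0}(1-\cos p\cdot z)\,D^2U(z)v\cdot v\ge c|p|^2 .
\end{equation}
The tail omitted in $L$ is $o(|p|^2)$. We deduce \eqref{phonon} from the following result of Lebl\'e \cite[Section 2.8]{Le}. Let
$$
T_{\alpha,v}(p)=\sum_{z\in\Lambda}((z+p)\cdot v)^2e^{-\pi|z+p|^2/\alpha}.
$$
For each unit vector $v$ and each $\alpha_0>0$ there is $c>0$ such that
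$$
T_{\alpha,v}(p)-T_{\alpha,v}(0)\ge c|p|^2e^{-\pi|e_1|^2/\alpha}
$$
for all $\alpha<\alpha_0$ and all $p$ in the Voronoi cell of $\Lambda$. Here $|e_1|$ is the lattice spacing.

For the potential $e^{-\pi\alpha|Y|^2}$, Poisson summation turns the left side of \eqref{phonon} into $4\pi^2\alpha^{-1}(T_{\alpha,v}(p/2\pi)-T_{\alpha,v}(0))$, computed on the dual lattice. That lattice is a rotated copy of $\Lambda$. Moreover,
$$
K_0(|Y|/\lambda)=\frac12\int_0^\infty e^{-\pi\alpha|Y|^2-1/(4\pi\lambda^2\alpha)}\,\frac{d\alpha}\alpha .
$$
So \eqref{phonon} holds for each $v$. Its left side divided by $|p|^2$ is continuous in $v$, uniformly in $p$. Hence $c$ can be taken independent of $v$.

\subsection*{Proof of Lemma \ref{noise}}

We use Dudley's entropy bound, Gaussian concentration and the Hanson--Wright inequality; see \cite{V}. The covariance of $\xi^{(i)}(x,v(x))$ and $\xi^{(j)}(x',v(x'))$ is
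\begin{equation}\label{cov}
\pm\ve^{-2}D^{i+j}(k*k)\bigl((x-x')/\ve+v(x)-v(x')\bigr).
\end{equation}
If $v$ has small strain, this kernel vanishes for $|x-x'|>C\ve$ and defines a bounded operator on $L^2$. At the price of constant factors in the definitions, the squares in (N1) and (N2) may be centered on a grid of mesh $b$. Since $r\le b^{-1/\gamma}$, there are then at most $b^{-C}$ of them.

For (N1), a unit ball contains $O(\log^2(1/b))$ of the points $x/\ve+Q(x)+\vp(x)$. So the Gaussian variable $\la\xi^{(n)}(Q+\vp),\psi\ra$ has standard deviation $\ls b^{-1}\log(1/b)$. With the same constant, it is Lipschitz in $L^2(\mathbb P)$ as a function of $(Q,\vp,b^2\psi)$ in the supremum norm. The parameter set has entropy $\ls t^{-1}\log(1/b)$ at resolution $t\le1$, because the unit ball of $C^2$ on a square has entropy $O(1/t)$. So the expected supremum is $\ls b^{-1}\log^2(1/b)$. By concentration, the supremum exceeds $b^{-1-\kappa}$ with probability at most $\exp(-b^{-\kappa})$. Now sum over squares and scales.

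For (N2), first fix $Q$ and $\psi$. Then $\la Z,\psi\ra$ is a bilinear form in Gaussian fields with covariances \eqref{cov}. Its kernel is $\psi(x)\Gamma_b(x-x')$, composed in the third case with $L\Gamma_{b'}$, whose kernel has bounded $L^1$ norm. The Hilbert--Schmidt norm is therefore $\ls b/\bar b=b^{1/10}$. By the Hanson--Wright inequality, the deviation from the mean exceeds $b^{1/20}$ with probability at most $2\exp(-cb^{-1/20})$.

Since $\|\Gamma_b\|_\infty\ls1$, formula \eqref{cov} shows that replacing $Q$ by a constant changes the mean by $O(\ve^{1/6})$. For constant $Q$ the fields are stationary, and their law does not depend on the constant. So the mean is then $c_Z\int\psi$. For the second product, $c_Z$ pairs the even kernel $\Gamma_b$ with the odd function $D^3(k*k)$, so it vanishes.

Now take a net of resolution $b^{1/40}$ for $(Q,\bar b^2\psi)$ in the supremum norm. Its entropy is $\ls b^{-1/40}$, so a union bound applies. Since $b/\bar b\le b^{1/40}$, it is also a net of resolution $Cb^{1/40}$ in $|\cdot|_b$. By (N1) and \eqref{lip}, passing to the net changes $\la Z-c_Z,\psi\ra$ by $O(b^{1/40-2\kappa})$. This proves (N2).

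For (N3), write for each fixed $a$
$$
\xi(\cdot,a)=Y_0+\sum_{i=1,2}\nabla_iY_i,\qquad Y_0=S_1\xi,\qquad Y_i=\nabla_i^*\Bigl(\sum_j\nabla_j\nabla_j^*\Bigr)^{-1}(1-S_1)\xi .
$$
The fields $Y_i(x,a)$ and their derivatives in $a$ are Gaussian with variances $\ls\log(1/\ve)$, and they are $N\Lambda$-periodic in $a$. Concentration and a union bound show that $|Y_i|$, $|D_aY_i|$ and $|DV|$ are everywhere at most $K$, outside an event of probability $CN^4\exp(-\ve^{-1/60})$. In the sum over $x$, a shift of the index turns $(\nabla_iY_i)(x,v(x))$ into
$$
\ve^{-1}\bigl(Y_i(x+\ve e_i,v(x))-Y_i(x+\ve e_i,v(x+\ve e_i))\bigr),
$$
which is bounded by $K|\nabla v(x)|$. These terms agree for $u$ and $v$ outside $B_{t+2\ve}$. This gives (N3). \qed

\end{document}
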